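\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Real}{\mathbb R}
\newcommand{\Cplex}{\mathbb C}
\newcommand{\Disk}{\mathbb D}
\newcommand{\Circ}{\mathbb T}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\divg}{\operatorname{div}}
\def\e{\epsilon}
\def\eproof{$\Box$ \medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Hausdorff dimension and M\"obius energy on quasifuchsian space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an exact integral formula for the Hausdorff dimension $h$ of a quasifuchsian limit set. Its quadratic term at the fuchsian locus is the Weil-Petersson metric. We use it to determine $h$ to leading order for all quasifuchsian groups with $h=1+O(1/\mathrm{genus})$ whose conformal boundary contains a surface of large systole and definite spectral gap. The limit sets decompose into Weil-Petersson curves, and area times $h-1$ converges to $1/\pi$ times the sum of their M\"obius energies, plus a quadratic remainder. Every Weil-Petersson curve occurs. Thus O'Hara's M\"obius energy of a plane curve is a limit of rescaled Hausdorff dimensions. We also prove that in this range every critical point of $h$ is fuchsian.
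\end{abstract}

\section{Statement of results}

Let $S$ be a closed surface of genus at least two and $QF(S)$ its quasifuchsian space. We write $Q(X,Y)$ for the group with conformal boundary components $X$ and $Y$, and $h:QF(S)\to[1,2)$ for the Hausdorff dimension of the limit set. If $X=\Disk/\Gamma$, then $Q(X,Y)$ is described by a Riemann map $f:\Disk\to\hat\Cplex$ onto the domain covering $X$. The Schwarzian derivative $\phi$ of $f$ is a quadratic differential on $X$. We put
$$\|\phi(z)\|=\tfrac14(1-|z|^2)^2|\phi(z)|,\qquad \|\phi\|_2^2=\int_X\|\phi(z)\|^2\,dA,$$
where $dA$ is hyperbolic area.

Bowen \cite{Bow79} showed that $h=1$ exactly when $X=Y$. By work of Bridgeman-Taylor \cite{BT08} and McMullen \cite{McM08}, the Hessian of $h$ there is the Weil-Petersson metric. In our notation McMullen's formula says that, for fixed $X$ and $Y\to X$,
\begin{equation}
\area(X)\,(h-1)=\left(\tfrac23+o(1)\right)\|\phi\|_2^2 .
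\label{mcm}
\end{equation}
We ask what replaces (\ref{mcm}) when $Y$ is not close to $X$.

Our first answer holds on all of $QF(S)$. A unit tangent vector $v$ to $X$ lifts to a pair $(z,w)$, where $z\in\Disk$ is its base point and $w$ is its forward endpoint on the unit circle $\Circ$. Move $z$ to $0$ by an automorphism of $\Disk$, compose $f$ with a M\"obius map so that $f(z)=z+O(z^3)$, and set
$$|b(v)|=\left|\frac1{f(w)}-\frac1w\right| .$$
Let $\hat\mu$ be the measure on $T^1X$ obtained by integrating the Patterson-Sullivan measures on the fibers against $dA$ (see section \ref{ps}). We scale it to have total mass $\area(X)$.

\begin{theorem}
For every quasifuchsian group $Q(X,Y)$,
$$1-\frac1h=\frac1{\area(X)}\int_{T^1X}|b|^2\,d\hat\mu .$$
\label{exact}
\end{theorem}

Both Bowen's theorem and (\ref{mcm}) follow quickly. Our main result evaluates this integral in large genus. The answer involves the {\em M\"obius energy} of a rectifiable Jordan curve $\gamma\subset\Cplex$,
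$$E(\gamma)=\int_\gamma\int_\gamma\big(1-\cos\theta(x,y)\big)\frac{|dx|\,|dy|}{|x-y|^2},\qquad \theta(x,y)=\arg\frac{dx\,dy}{(x-y)^2}.$$
This is O'Hara's knot energy \cite{OH91,FHW94}, in the cosine form of Doyle and Schramm, which vanishes on circles. A {\em Weil-Petersson curve} is a quasicircle whose Riemann map has $\|\phi\|_2^2=\int_\Disk\|\phi(z)\|^2dA<\infty$. All smooth Jordan curves are Weil-Petersson.

A sequence of closed hyperbolic surfaces $X_n$ is {\em expanding} if its systoles tend to infinity and the first nonzero Laplace eigenvalues $\lambda_1(X_n)$ are bounded away from zero. Principal congruence covers of a compact arithmetic surface give examples \cite{BS94,SX91}. Let $Q_n=Q(X_n,Y_n)$ have Riemann map $f_n$ and Schwarzian $\phi_n$. A {\em limit based at $z_n\in X_n$} is a univalent locally uniform limit of maps $M_n\circ f_n\circ A_n$, where $M_n$ is M\"obius and $A_n\in\mathrm{Aut}(\Disk)$ sends $0$ to a lift of $z_n$. A limit that is not M\"obius is a {\em bubble}. A finite or countable family of bubbles $f^j$ based at $z_n^j$ is {\em complete} if $d(z^i_n,z^j_n)\to\infty$ for $i\ne j$, and
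\begin{equation}
\lim_{J\to\infty}\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup\Big\{\|\phi_n(z)\| : z\notin\bigcup_{j\le J}B(z_n^j,R)\Big\}=0 .
\label{complete}
\end{equation}

\smallskip
\noindent{\bf Main Theorem}
{\em Let $X_n$ be expanding and let $Q_n=Q(X_n,Y_n)$ be any sequence for which $\area(X_n)(h(Q_n)-1)$ is bounded. Then a subsequence has a complete family of bubbles $f^j$. Each $f^j$ is the Riemann map of a Weil-Petersson curve $\gamma^j$, and if $\phi^j$ is its Schwarzian then
$$\lim_{n\to\infty}\area(X_n)\big(h(Q_n)-1\big)=\frac1\pi\sum_jE(\gamma^j)+\frac23\Big(\lim_{n\to\infty}\|\phi_n\|_2^2-\sum_j\|\phi^j\|_2^2\Big).$$
The hypothesis holds whenever the Weil-Petersson distances $d_{WP}(X_n,Y_n)$ are bounded.}
\smallskip

Here the Weil-Petersson norm of a harmonic Beltrami differential is its $L^2(dA)$ norm. The last term in the formula is non-negative. So McMullen's formula is correct for the part of the deformation that is spread thinly over the surface, and wherever the deformation concentrates it is replaced by M\"obius energy. Every possible bubble occurs, and this characterizes the M\"obius energy.

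\begin{corollary}
Let $X_n$ be expanding and let $\gamma$ be a Weil-Petersson curve with Riemann map $f$. Then
$$E(\gamma)=\pi\cdot\min\ \liminf_{n\to\infty}\ \area(X_n)\big(h(Q_n)-1\big),$$
where the minimum is over all sequences $Q_n=Q(X_n,Y_n)$ having $f$ as a limit.
\label{energy}
\end{corollary}

In particular the groups in the main theorem need not be close to fuchsian. Their limit sets can approximate any smooth Jordan curve, however convoluted. Nevertheless we prove

\begin{theorem}
For all $\lambda,C>0$ there is an $L$ with the following property. Suppose $X$ has systole at least $L$ and $\lambda_1(X)\ge\lambda$, and that $Q(X,Y)$ is a critical point of $h:QF(S)\to\Real$. If $h(Q(X,Y))\le1+C/\area(X)$, or if $d_{WP}(X,Y)\le C$, then $Q(X,Y)$ is fuchsian.
\label{critical}
\end{theorem}

We make no claim about critical points outside this range.

\subsection{Background}

Bridgeman \cite{Bri10} gave a second proof of (\ref{mcm}), by finding the null vectors of the pressure form on $QF(S)$. He also showed that $h$ has no local maxima. Bridgeman, Canary and Sambarino raised the possibility that all critical points are fuchsian, and proved the following. A {\em bending pair} of a Jordan domain $\Omega$ is a pair of distinct points of $\partial\Omega$ lying on the boundary of a round disk in $\Omega$. The domain is {\em moderately bent} if for each bending pair some circle meets $\partial\Omega$ transversely in exactly that pair.

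\begin{theorem}{(Bridgeman-Canary-Sambarino, \cite{BCS26})}
If a quasifuchsian group is not fuchsian and one component of its domain of discontinuity is moderately bent, then it is not a critical point of $h$.
\label{bcs}
\end{theorem}

We use this result, and a localized form of its bending argument, to prove theorem \ref{critical}. Critical points on other deformation spaces are studied in \cite{DSV26}. Lemma \ref{rigid} below is a low regularity version of Blatt's theorem that the only planar critical curves of $E$ are circles \cite{Bla20}.

Bishop \cite{Bis25} proved that Weil-Petersson curves are exactly the plane curves of finite M\"obius energy. The other well-known energy on these curves is the universal Liouville action \cite{TT06}, or Loewner energy, which is a renormalized volume \cite{BBVW25}. Corollary \ref{energy} places M\"obius energy in a similar relation to Hausdorff dimension. The kernel used in lemma \ref{dirichlet} is related to the Kerzman-Stein kernel, whose link with M\"obius energy appears in Barrett-Bolt \cite{BB07}.

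Theorem \ref{exact} is proved by a divergence identity, in the manner of the integral formulas of Ledrappier and Yue for closed negatively curved manifolds (see \cite{Yue91}). The function $u$ below is a power of the density of Nayatani's metric \cite{Nay97}. For second order expansions of the dimension of general quasicircles see Ivrii \cite{Ivr15}.

\section{Riemann maps and Patterson-Sullivan measures}

Gradients, Laplacians, distances and balls $B(z,R)$ in $\Disk$ or $X$ refer to the metric of curvature $-1$. We write $m$ for normalized Lebesgue measure on $\Circ$ and $g_t$ for the geodesic flow.

\subsection{Univalent maps}

Let $f:\Disk\to\hat\Cplex$ be univalent. For $w\in\Circ$ and $x\notin f(\Disk)$ put
$$p(z,w)=\frac{1-|z|^2}{|z-w|^2},\qquad k(z,x)=\frac{(1-|z|^2)|f'(z)|}{|f(z)-x|^2}.$$
The kernel $k$ is natural under $\mathrm{Aut}(\Disk)$. Composing $f$ with a M\"obius map $M$ divides it by $|M'(x)|$. So $k(z,x)/k(z',x)$ and $\nabla\log k$ do not depend on the normalization of $f$, and make sense for $x=\infty$. In the variable $z$ we have
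\begin{equation}
\Delta\log p=\Delta\log k=-1 .
\label{lap}
\end{equation}

The pairs $(f,x)$ with $f(z)=z+O(z^3)$ and $x\notin f(\Disk)$ form a compact space, on which $k(z,x)/k(z',x)$ is continuous. In this normalization $|\nabla\log k(0,x)|=1/|x|$. The classical bounds of Bieberbach and Nehari therefore give
\begin{equation}
|\nabla\log k|\le2,\qquad\|\phi(z)\|\le\tfrac32 .
\label{univ}
\end{equation}
By the mean value inequality $\|\phi(z)\|^2\le C\int_{B(z,1)}\|\phi\|^2dA$. In particular, if $\|\phi\|_2<\infty$ on $\Disk$ then $\|\phi(z)\|\to0$ as $|z|\to1$.

For a unit vector $v\in\Cplex$ at $z$, let $\omega(v,x)=2v\,\partial_z\log k(z,x)$ and $\phi(v)=\phi(z)v^2$. Along a geodesic, with $x$ fixed,
\begin{equation}
(\log k)'=\Re\,\omega,\qquad\omega'=\tfrac12(\omega^2-1)+\phi .
\label{riccati}
\end{equation}
To see this, use the upper half-plane with geodesic $z=ie^t$, and take $x=\infty$. Then $\omega=1+zf''/f'$, and the second equation is the definition of the Schwarzian.

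Now let $f(\Disk)$ be a Jordan domain. We identify its boundary $\Lambda$ with $\Circ$ by $f$ and write $k(z,w)$ for $k(z,f(w))$. For $v=(z,w)$ define
$$\xi=\nabla\log p,\qquad b=\nabla\log k-\nabla\log p,\qquad\beta(v)=\omega(v,f(w))-1 .$$
Then $\xi$ is the unit vector pointing to $w$, and $|\beta|=|b|\le3$ is the quantity in theorem \ref{exact}. Write $g_tv=(z_t,w)$ and $U(v,t)=\exp\big(-\frac12\int_0^t\beta(g_\tau v)\,d\tau\big)$. Equation (\ref{riccati}) becomes
\begin{equation}
\frac{k(z_t,w)}{k(z,w)}=\frac{e^t}{|U(v,t)|^{2}},\qquad\frac d{dt}\Big(e^{-t}U(v,t)\beta(g_tv)\Big)=e^{-t}U(v,t)\phi(g_tv).
\label{ode}
\end{equation}

Riemann maps of $K$-quasidisks have uniformly quasiconformal extensions to $\hat\Cplex$. We normalize these by $f(0)=0$, $f'(0)=1$, $f(\infty)=\infty$. They then form a precompact family for uniform convergence on $\overline\Disk$, and the limits are again Riemann maps of bounded quasidisks.

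\subsection{Patterson-Sullivan measures \label{ps}}

Let $f$ be the Riemann map of $Q(X,Y)$. By Sullivan \cite{Sul79}, the limit set carries a conformal measure $\mu$ of dimension $h$ for the group, unique up to scale. Set
$$d\mu_z=k(z,\cdot)^h\,d\mu,\qquad u(z)=\mu_z(\Circ),\qquad e(z)=\int|b|^2d\mu_z .$$
The measures $\mu_z$ are $\Gamma$-equivariant and, up to a common factor, independent of the normalization of $f$. So $u$ and $e$ are functions on $X$, and $d\hat\mu=d\mu_z\,dA(z)$ is a measure on $T^1X$. We always scale $\mu$ so that $u$ has mean $1$ on $X$. By (\ref{univ}), $|\nabla\log u|\le4$.

If $f(\Disk)\subset\Cplex$ is a $K$-quasidisk, $x\in\Lambda$ and $r<\operatorname{diam}\Lambda$, there is a $z$ with $|f(z)-x|\le r$ and $\dist(f(z),\Lambda)\ge c_Kr$. Then $k(z,\cdot)\ge c_K/4r$ on $\Lambda\cap\{|y-x|<r\}$. Hence
\begin{equation}
\mu\{y:|y-x|<r\}\le C_K\,r^h\sup u .
\label{frostman}
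\end{equation}

\subsection{Weil-Petersson curves}

We use two standard facts (see \cite{Cui00,TT06,Bis25}). A bounded Weil-Petersson curve is rectifiable. Its Riemann map has a quasiconformal extension whose Beltrami coefficient is square integrable for the hyperbolic area of $\hat\Cplex-\overline\Disk$.

\section{Integral formulas for Hausdorff dimension}

{\bf Proof of theorem \ref{exact}:}
Consider the vector field $V(z)=\int(b-\xi)\,d\mu_z$ on $X$. We have $\nabla\log k=b+\xi$ and $|\xi|=1$. Also $b-\xi=\nabla\log k-2\nabla\log p$ has divergence $1$ by (\ref{lap}). Therefore
$$\divg\big(k^h(b-\xi)\big)=k^h\big(h|b|^2-h+1\big).$$
Integrating against $\mu$ gives
\begin{equation}
\divg V=he-(h-1)u .
\label{div}
\end{equation}
The theorem follows on integrating over $X$. \eproof

If $h=1$, then $b(\cdot,w)\equiv0$ for some $w$, and $\phi=0$ by (\ref{ode}). This is Bowen's theorem.

There is a second formula in which area is not weighted by $u$. Let $\langle\cdot\rangle$ denote the mean for the probability measure $\bar\mu_z=\mu_z/u(z)$, and put
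$$D(z)=|\langle\xi\rangle|^2+\langle|b|^2\rangle-|\langle b\rangle|^2\ \ge0 .$$
As $\nabla\log u=h\langle b+\xi\rangle$, equation (\ref{div}) gives $\divg(V/u)=hD-(h-1)$. Thus
\begin{equation}
1-\frac1h=\frac1{\area(X)}\int_XD\,dA .
\label{second}
\end{equation}

\begin{lemma}
The following hold for every quasifuchsian group and every $z\in\Disk$.
\begin{enumerate}
\item $\|\phi(z)\|^2\le C\int_{B(z,1)}D\,dA$ for a universal $C$. Hence $\|\phi\|_2^2\le C\area(X)(h-1)$.
\item For each $a>0$ there is a universal $\eta(a)>0$ such that, if an arc of visual length at most $\eta$ from $z$ has $\bar\mu_z$-measure at least $a$, then $\int_{B(z,1)}D\,dA\ge\eta$.
\end{enumerate}
\label{local}
\end{lemma}

{\bf Proof:} Take $z=0$ and $B=B(0,1)$. The measures $\bar\mu_z$, $z\in B$, agree up to a factor $e^{8}$ with $\bar\mu_0$. Using primes for a second point $w'$,
$$1-|\langle\xi\rangle|^2=\tfrac12\iint|\xi-\xi'|^2d\bar\mu_z\,d\bar\mu_z,\qquad\langle|b|^2\rangle-|\langle b\rangle|^2=\tfrac12\iint|b-b'|^2d\bar\mu_z\,d\bar\mu_z .$$
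With $x=f(w)$ and $x'=f(w')$ we have $|b-b'|=(1-|z|^2)|d\psi/dz|$, where
\begin{equation}
\psi(z)=\log\frac{(f(z)-x)(z-w')}{(f(z)-x')(z-w)} .
\label{psi}
\end{equation}

(1) By (\ref{univ}) we may assume $D<1/2$ somewhere in $B$. Then the pairs with $|w-w'|\ge c$ have $\bar\mu_0\times\bar\mu_0$-measure at least $c$, for a universal $c>0$. For such a pair, $\phi$ is the Schwarzian of $e^{\psi}(z-w)/(z-w')$. So $\phi(0)$ is a function of the first three derivatives of $\psi$ at $0$. This function vanishes at the origin and is smooth near it, uniformly in the pair. By Cauchy's estimates, $\|\phi(0)\|^2\le C\int_B|b-b'|^2dA$ when the integral is small. By (\ref{univ}) the same holds when it is not small. Now integrate over these pairs. The last assertion follows from (\ref{second}).

(2) Suppose not. Normalize the counterexamples by $f(z)=z+O(z^3)$, and regard $\bar\mu_0$ as a measure on pairs $(w,f(w))$. In the limit we obtain a univalent $f$, an exponent $h\in[1,2]$, and a probability measure on $\Circ\times(\hat\Cplex-f(\Disk))$ whose first marginal has an atom. The function $D$ formed from these data vanishes on $B$.

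As $\langle\xi\rangle=0$, each $(w,x)$ in the support can be paired with some $(w',x')$ in the support having $w'\ne w$. The function (\ref{psi}) is then constant. Hence $f$ is the identity and $x=w$. Now $\langle\xi\rangle=0$ says that $\int p(z,w)^hd\bar\mu_0$ is constant. Its Laplacian is $h(h-1)$ times itself, so $h=1$ and the marginal is $m$. This is a contradiction. \eproof

\section{Groups of small dimension}

From now on $X_n$ is expanding. We attach a subscript $n$ to the objects defined by $Q_n=Q(X_n,Y_n)$, and omit it when there is no ambiguity. Constants do not depend on $n$, and statements are for all large $n$. Since the systoles diverge, any fixed ball in $\Disk$ eventually embeds in $X_n$.

Call $Q_n$ {\em bounded} if the limit sets are $K$-quasicircles for a single $K$, and $\sup\|\phi_n\|_2<\infty$. In this section we show that $Q_n$ is bounded if and only if $\area(X_n)(h_n-1)$ is bounded.

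\begin{lemma}
If $\area(X_n)(h_n-1)$ is bounded, then $Q_n$ is bounded.
\label{converse}
\end{lemma}

{\bf Proof:} Lemma \ref{local} bounds $\|\phi_n\|_2$. So every limit $f$ of a subsequence has $\|\phi(z)\|\to0$ as $|z|\to1$. We claim that
\begin{equation}
\inf_{t\in\Real}k(z_t,x)=0
\label{claim}
\end{equation}
for every such $f$, every geodesic $z_t$ and every $x\notin f(\Disk)$.

Suppose not. Take $x=\infty$, so that $k(z,x)$ is proportional to $\ell(z)=(1-|z|^2)|f'(z)|$. On either half of the geodesic, oriented outward, $\omega$ is bounded and $\omega'=\frac12(\omega^2-1)+o(1)$. Every bounded solution of the limiting equation other than $\omega\equiv1$ tends to the attracting point $-1$. Therefore $\omega\to1$ or $\omega\to-1$. Since $\ell$ is bounded below, $\omega\to1$.

Thus $\ell$ grows exponentially in both directions, with rate tending to $1$. As $f(z_t)$ has Euclidean speed $\ell/2$, we get $|f(z_t)|\le\ell(z_t)$ for large $|t|$. Let $z,z'$ be far out on opposite halves with $\ell(z)=\ell(z')$. By Koebe's theorem, $f(z)$ and $f(z')$ are at distance at least $\ell(z)/4$ from the complement of $f(\Disk)$. They are within $2\ell(z)$ of each other. Hence $k(z,y)/k(z',y)\in[1/81,81]$ for all $y\notin f(\Disk)$.

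It follows that, for large $n$, the measures $\bar\mu_z$ and $\bar\mu_{z'}$ of $Q_n$ agree up to a universal factor. The perpendicular bisector of $[z,z']$ cuts $\Circ$ into two arcs, one visually small from $z$ and the other visually small from $z'$. So lemma \ref{local}(2) applies at $z$ or at $z'$, with a universal $\eta$. For any $N$ we can choose $N$ such pairs with disjoint unit balls. Then $\int_{X_n}D\,dA\ge N\eta$ for large $n$ in the subsequence. This contradicts (\ref{second}) and proves (\ref{claim}).

By compactness there is now a $T$ such that, for all large $n$, all geodesics and all $x\in\Lambda_n$,
$$\min_{|\tau-t|\le T}\log k(z_\tau,x)\le\log k(z_t,x)-1\quad\mbox{for all }t .$$
Let $x$ be the image of the forward endpoint. As $\Lambda_n$ is a quasicircle, $k(z_\tau,x)\to\infty$ as $\tau\to\infty$. Apply the inequality at the point where $k$ is least on $[t,\infty)$. This gives a $\tau\in[t-T,t)$ with $\log k(z_\tau,x)\le\log k(z_t,x)-1$. Iterating, we find that for any $z,z'\in\Disk$ there is an $x\in\Lambda_n$ with
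$$d(z,z')\le T\log\frac{k(z',x)}{k(z,x)}+C .$$
Normalize $f_n(\Disk)$ to be bounded, and let $\delta$ be the smaller of the distances from $f_n(z)$ and $f_n(z')$ to $\Lambda_n$. By Koebe's theorem the right side is at most
$$3T\log\big(1+|f_n(z)-f_n(z')|/\delta\big)+C .$$
By Gehring-Osgood \cite{GO79}, a simply connected domain whose hyperbolic metric satisfies such a bound is a $K$-quasidisk, with $K$ depending only on the constants. \eproof

For the other direction we express $\beta$ in terms of $\phi$. Let
$$\beta^T(v)=-\int_0^Te^{-t}U(v,t)\phi(g_tv)\,dt .$$

\begin{lemma}
If $Q_n$ is bounded, then
$$\sup u\le C,\qquad\|u-1\|_{L^2(X_n)}\le C,\qquad\|\beta-\beta^T\|_{L^2(\hat\mu)}\le Ce^{-T/2}\quad(T\ge0).$$
In particular $\area(X_n)(h_n-1)$ is bounded.
\label{apriori}
\end{lemma}

{\bf Proof:} By compactness of $K$-quasidisks there is a $\delta>0$ such that $|\beta(z,w)|\ge1/10$ implies $\int_{B(z,1)}\|\phi\|^2dA\ge\delta$. The $1$-neighborhood of a geodesic segment of length at most half the systole embeds in $X_n$. On such a segment, therefore, $|\beta|\ge1/10$ on a set of length at most $2\|\phi\|_2^2/\delta$. As $|\beta|\le3$, it follows that $\int_0^t|\beta(g_\tau v)|\,d\tau\le C+t/5$ for all $v$ and $t\ge0$. Thus
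\begin{equation}
|U(v,t)|^{\pm1}\le Ce^{t/10}.
\label{U}
\end{equation}
By (\ref{ode}) we conclude that $\beta=\lim_{T\to\infty}\beta^T$.

For fixed $w$ the map $z\mapsto z_t$ has Jacobian $e^{-t}$. So by (\ref{ode}), for any function $F\ge0$ on $T^1X_n$,
$$\int F(g_tv)\,e^{(h-1)t}|U(v,t)|^{-2h}d\hat\mu(v)=\int F\,d\hat\mu .$$
With (\ref{U}) and $1\le h\le2$, this shows that $e^{-t}U(\cdot,t)\,\phi\circ g_t$ has norm at most $Ce^{-t/2}\|\phi\|_{L^2(\hat\mu)}$ in $L^2(\hat\mu)$. Let $M=\sup u\ge1$. Then
\begin{equation}
\|\beta-\beta^T\|_{L^2(\hat\mu)}\le Ce^{-T/2}M^{1/2},\qquad\int e\,dA\le CM .
\label{M}
\end{equation}

It remains to bound $M$. We have $V=2\int b\,d\mu_z-\nabla u/h$ and $|\int b\,d\mu_z|^2\le ue$. Multiplying (\ref{div}) by $u$ and integrating by parts gives
$$\frac1h\int|\nabla u|^2dA\le2\int|\nabla u|\sqrt{ue}\ dA+h\int ue\,dA .$$
Hence $\int|\nabla u|^2dA\le C\int ue\,dA\le CM^2$. The spectral gap now gives $\|u-1\|_{L^2}\le CM$.

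Let $u(z)=M$. For each $w$, (\ref{univ}), (\ref{ode}) and (\ref{U}) show that $k(\cdot,w)^h\ge ce^{4t/5}k(z,w)^h$ on $B(z_t,1)$. If $B(z,t+1)$ embeds in $X_n$, we obtain
$$ce^{4t/5}M\le\int_{B(z,t+1)}u\,dA\le Ce^t+Ce^{t/2}M,$$
the second inequality by Cauchy-Schwarz. Choosing $t$ large but fixed bounds $M$. The last assertion follows from (\ref{M}) and theorem \ref{exact}. \eproof

\begin{lemma}
If $d_{WP}(X_n,Y_n)$ is bounded, then $Q_n$ is bounded.
\label{wp}
\end{lemma}

{\bf Proof:} On surfaces of systole at least $1$, the supremum norm of a harmonic Beltrami differential is at most a universal multiple of its Weil-Petersson norm \cite{Teo09}. Lengths change by bounded factors over bounded Teichm\"uller distances. So a Weil-Petersson path of bounded length from $X_n$ keeps a large systole and has bounded Teichm\"uller length. This bounds $K$.

Along the path let $\Omega=f(\Disk)$ and $\Omega'$ be the two domains, with $\infty\in\Lambda$. A Beltrami differential $\nu$ on $\Omega'$ changes $\phi$, viewed on $\Omega$, by $-\frac6\pi\int_{\Omega'}\nu(y)(y-x)^{-4}\,d^2y$. The Euclidean integral $\int_{\Omega'}|y-x|^{-4}d^2y$ is at most a universal multiple of the hyperbolic area density of $\Omega$ at $x$. The same holds with the domains exchanged. By Cauchy-Schwarz and unfolding, $\|\dot\phi\|_2\le C\|\nu\|_{L^2}$. This bounds $\|\phi_n\|_2$. \eproof

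\section{M\"obius energy}

Let $Q_n$ be bounded, and choose any base points. After passing to a subsequence, the normalized maps converge uniformly on $\overline\Disk$ to a map $f$, and the measures $\mu_n$ converge weakly to a measure $\mu$. By Fatou's lemma $\gamma=f(\Circ)$ is a Weil-Petersson curve. Since $h_n\to1$, the functions $u_n$ and $e_n$ converge locally uniformly to
$$u=\int k\,d\mu,\qquad e=\int|b|^2k\,d\mu .$$

\begin{lemma}
The measure $\mu$ is arclength on $\gamma$ divided by $2\pi$. In particular, if $f$ is M\"obius then $\mu_0=m$.
\label{arclength}
\end{lemma}

{\bf Proof:} By lemma \ref{apriori}, $u$ is bounded and Lipschitz, and $u-1\in L^2(\Disk,dA)$. So $u(z)\to1$ as $|z|\to1$. By (\ref{frostman}), $d\mu=\rho\,|dx|/2\pi$ for a bounded function $\rho$ on the rectifiable curve $\gamma$.

For almost every $w$ two things hold. First, $f'$ has a finite nonzero angular limit at $w$. So as $r\to1$, $f(rw)$ approaches $x=f(w)$ along the normal, at distance $\delta\sim(1-r)|f'(w)|$. Second, the blow-ups of $\mu$ at $x$ converge to $\rho(x)/2\pi$ times length on the tangent line. Estimate (\ref{frostman}) controls the tails, and so
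$$\lim_{r\to1}u(rw)=\frac{\rho(x)}{2\pi}\int_\Real\frac{2\delta\,ds}{\delta^2+s^2}=\rho(x).$$
Therefore $\rho=1$ almost everywhere. \eproof

\begin{lemma}
$\displaystyle\int_\Disk e\,dA=\frac1\pi E(\gamma).$
\label{dirichlet}
\end{lemma}

{\bf Proof:} We use the formula of Richter-Sundberg \cite{RS91} (see also \cite[Chapter 7]{EKMR14}). If $F$ is holomorphic on $\Disk$ and has radial limit $F(w)$ at $w\in\Circ$, then
$$\frac1\pi\int_\Disk|F'(z)|^2p(z,w)\,d^2z=\left\|\frac{F(z)-F(w)}{z-w}\right\|_{H^2}^2 .$$
Here $d^2z$ is Euclidean area and the Hardy norm is taken with respect to $m$. For almost every $w$ we apply this to
$$F_w(z)=\frac{\sqrt{f'(z)}\sqrt{f'(w)}\,(z-w)}{f(z)-f(w)},$$
whose radial limit at $w$ is $1$. We have $|F_w|^2p=|f'(w)|k$ and $|b|=(1-|z|^2)|F_w'/F_w|$. Also $d\mu=|f'|\,dm$ by lemma \ref{arclength}. Thus
$$\int_\Disk e\,dA=4\int_\Circ\int_\Disk|F_w'|^2p\,d^2z\,dm(w)=\frac1\pi\int_\Circ\int_\Circ\frac{|F_w(z)-1|^2}{|z-w|^2}\,|dz|\,|dw| .$$
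The left side is finite by Fatou's lemma. So $H_w=(F_w-1)/(z-w)$ lies in $H^2$ for almost every $w$. On $\Circ$ the function $(F_w-1)^2/|z-w|^2$ equals $-zwH_w^2$, which has mean zero. We may therefore replace $|F_w-1|^2$ in the last integral by
$$|F_w-1|^2-\Re\big((F_w-1)^2\big)=|F_w|^2-\Re(F_w^2).$$
Finally, with $x=f(z)$ and $y=f(w)$,
$$F_w(z)^2\,\frac{|dz|\,|dw|}{|z-w|^2}=\frac{dx\,dy}{(x-y)^2},$$
and the lemma follows. \eproof

The linearization of $\beta$ is $\alpha=\lim_{T\to\infty}\alpha^T$, where $\alpha^T(v)=-\int_0^Te^{-t}\phi(g_tv)\,dt$. Let $d\hat m=p\,dm\,dA$ be Liouville measure and put $a(z)=\int|\alpha|^2p\,dm$.

\begin{lemma}
On a closed surface, or on $\Disk$ when $\|\phi\|_2<\infty$, we have $\int a\,dA=\frac23\|\phi\|_2^2$.
\label{linear}
\end{lemma}

{\bf Proof:} If $v=(0,w)$ and $r=\tanh(t/2)$, then $\phi(g_tv)=\frac14(1-r^2)^2w^2\phi(rw)$. Averaging over $w$, and then over the base point, gives
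$$\int\phi(g_tv)\overline{\phi(v)}\,d\hat m=\cosh^{-4}(t/2)\,\|\phi\|_2^2 .$$
As $\hat m$ is flow invariant, $\int|\alpha|^2d\hat m=\|\phi\|_2^2\int_0^\infty e^{-t}\cosh^{-4}(t/2)\,dt=\frac23\|\phi\|_2^2$. \eproof

For fixed $X$ and $Y\to X$ we have $\hat\mu\to\hat m$ and, by (\ref{ode}), $\beta=\alpha+o(\|\phi\|_2)$. So theorem \ref{exact} and lemma \ref{linear} recover McMullen's formula (\ref{mcm}).

\medskip
\noindent{\bf Proof of main theorem:}

The last assertion follows from lemmas \ref{wp} and \ref{apriori}. For the rest, $Q_n$ is bounded by lemma \ref{converse}, and we may assume that $\|\phi_n\|_2$ converges.

We first choose the bubbles. Suppose $J\ge0$ of them have been chosen, and let $s_J$ be the limit in $n$ and $R$ appearing in (\ref{complete}). If $s_J=0$ we stop. Otherwise, along a subsequence, we choose points $z_n^{J+1}$ that diverge from the earlier ones and have $\|\phi_n(z_n^{J+1})\|\ge s_J/2$. We take a limit based there. It has $\|\phi^{J+1}\|_2\ge cs_J$. Since $\sum\|\phi^j\|_2^2\le\lim\|\phi_n\|_2^2$, we have $s_J\to0$. A diagonal subsequence then has a complete family.

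By theorem \ref{exact} and lemma \ref{linear},
\begin{equation}
\area(X_n)\Big(1-\frac1{h_n}\Big)-\frac23\|\phi_n\|_2^2=\int_{X_n}(e_n-a_n)\,dA .
\label{difference}
\end{equation}
Let $W=\bigcup_{j\le J}B(z_n^j,R)$. We let $n$, then $R$, then $J$ tend to infinity. By lemmas \ref{dirichlet} and \ref{linear}, the integral over $W$ tends to
$$\sum_j\Big(\frac1\pi E(\gamma^j)-\frac23\|\phi^j\|_2^2\Big).$$
Both parts of this sum converge, because $\int e_n\,dA$ and $\|\phi_n\|_2$ are bounded. It remains to show that the integral over $X_n-W$ tends to $0$.

By lemma \ref{apriori} and the invariance of $\hat m$, replacing $\beta,\alpha$ by $\beta^T,\alpha^T$ changes this integral by at most $Ce^{-T/2}$. Fix $T$ and $\e>0$. We claim that there is a $\delta>0$ such that, if $n$ is large and $\|\phi_n\|<\delta$ on $B(z,1)$, then
\begin{equation}
\left|\int|\beta^T|^2d\mu_z-\int|\alpha^T|^2p\,dm\right|\le\e\int_{B(z,T+1)}\|\phi_n\|^2dA .
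\label{diffuse}
\end{equation}
Otherwise, take a limit based at a sequence of counterexamples with $n\to\infty$ and $\delta\to0$. The limit map is M\"obius. So $U\to1$ uniformly for $t\le T$ over the base point, and $\mu_z\to m$ by lemma \ref{arclength}. Let $N_n^2$ be the integral on the right of (\ref{diffuse}). A subsequence of the holomorphic differentials $\phi_n/N_n$ converges uniformly on the ball of radius $T$. Then $\beta^T/N_n$ and $\alpha^T/N_n$ converge uniformly on $\Circ$ to the same continuous function. So the left side of (\ref{diffuse}) is $o(N_n^2)$, a contradiction.

By (\ref{complete}), inequality (\ref{diffuse}) eventually holds at every point of $X_n-W$. The integral of its right side over $X_n$ is at most $C_T\e$. Letting $\e\to0$ and then $T\to\infty$ shows that $X_n-W$ contributes nothing to (\ref{difference}). As $h_n\to1$, the theorem follows. \eproof

\noindent{\bf Proof of corollary \ref{energy}:}

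If $f$ is not M\"obius, we may take it as the first bubble. So the main theorem shows that the lower limit is always at least $E(\gamma)/\pi$.

For the reverse inequality let $\nu$ be a square integrable Beltrami coefficient extending $f$, with $\|\nu\|_\infty<1$. Write $X_n=\Disk/\Gamma_n$. Restrict $\nu$ to the hyperbolic ball about $\infty$ whose radius is a third of the systole. Extend it to the translates of this ball by $\Gamma_n$-invariance, and by zero elsewhere. The resulting coefficient $\nu_n$ defines a group $Q(X_n,Y_n)$. The limit sets are uniform quasicircles, and $f_n\to f$ because $\nu_n\to\nu$ almost everywhere.

We use a standard consequence of the area theorem. Normalize $f_n(z)=z+O(z^3)$ and write $g(\zeta)=1/f_n(1/\zeta)=\zeta+b_1/\zeta+\cdots$. Then $6|b_1|=|\phi_n(0)|$ and $\pi b_1=\int_\Disk g_{\bar\zeta}\,d^2\zeta$. Also $g(\Disk)$ has area at most $\pi$. By Cauchy-Schwarz, $|b_1|^2\le C\int_\Disk|\nu_n(1/\zeta)|^2d^2\zeta$. In invariant form,
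$$\|\phi_n(z)\|^2\le C\int_\Disk e^{-2d(z,\zeta)}|\nu_n(1/\bar\zeta)|^2dA(\zeta).$$
Integrating and unfolding,
$$\int_{X_n-B(0,R)}\|\phi_n\|^2dA\le C\int_\Disk|\nu(1/\bar\zeta)|^2\int_{\Disk-B(0,R)}e^{-2d(z,\zeta)}dA(z)\,dA(\zeta).$$
The right side is finite and tends to $0$ as $R\to\infty$. So $Q_n$ is bounded, there are no other bubbles, and $\|\phi_n\|_2\to\|\phi\|_2$. By the main theorem the limit is $E(\gamma)/\pi$. \eproof

\section{Critical points of Hausdorff dimension}

We first restate the condition $h'=0$. On the complement of the limit set define the invariant quadratic differential
$$q(z)=\iint\frac{(x-y)^2}{(z-x)^2(z-y)^2}\,\frac{d\mu(x)\,d\mu(y)}{|x-y|^{2h}} .$$
The measure $d\mu\,d\mu/|x-y|^{2h}$ is the Patterson-Sullivan current. At a critical point of $h$, the complex length of this current has zero derivative \cite[proof of Theorem 2]{Bri10}.

For a closed geodesic, Gardiner's formula \cite{Gar75} gives the derivative of complex length as a constant times the pairing of Beltrami differentials with $\sum(x-y)^2(z-x)^{-2}(z-y)^{-2}$. The sum is over the endpoints $x,y$ of its lifts. The formula extends to currents by the density of closed geodesics and the continuity of complex length \cite{BT08}. The tails are uniformly small, since geodesics at distance about $j$ from a base point have mass $O(e^{hj})$, the kernel is $O(e^{-2j})$, and $h<2$. So {\em at a critical point, $q$ vanishes on both domains.}

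Next we describe bending pairs where the Schwarzian is small. Suppose $f(w),f(w')$ is a bending pair of $f(\Disk)$. In {\em bending coordinates}, both $\Disk$ and the given round disk are the lower half-plane, $w=f(w)=0$, and $w'=f(w')=\infty$. The curve then lies in the closed upper half-plane.

\begin{lemma}
For all $K,\e$ there is a $\delta>0$ such that the following holds for every $K$-quasidisk in bending coordinates. If $\|\phi\|<\delta$ on $B(-ir,1)$, then $\arg f(r)<\e$ and $\arg f(-r)>\pi-\e$.
\label{flat}
\end{lemma}

{\bf Proof:} The maps $f(rz)/|f(-ir)|$ have uniformly quasiconformal extensions fixing $0$ and $\infty$. Any limit as $\delta\to0$ is M\"obius on the lower half-plane, so it is a rotation there. Its image contains the lower half-plane, so it is the identity. \eproof

\begin{lemma}
Let $\gamma$ be the curve of a limit of a bounded sequence. Suppose that for all $z\notin\gamma$,
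$$q(z)=\int_\gamma\int_\gamma\frac{(x-y)^2}{(z-x)^2(z-y)^2}\,\frac{|dx|\,|dy|}{|x-y|^2}=0 .$$
Then $\gamma$ is a circle.
\label{rigid}
\end{lemma}

{\bf Proof:} We first show that there are bending pairs with $|w-w'|$ arbitrarily small. If not, by compactness some pair bounds a shortest arc $I\subset\Circ$. The face of the convex hull of $\gamma$ that faces $f(\Disk)$ is a union of geodesics joining bending pairs, and it accumulates at every point of $\gamma$. So some bending pair has a point in the interior of $I$. Pairs belonging to different round disks do not link. Hence either this pair lies in $I$, or it belongs to the same disk as the first pair. Both cases give a shorter arc, a contradiction.

Take such a pair with $|w-w'|$ very small. Then $\|\phi\|$ is small on the $1$-neighborhood of the geodesic joining $w$ to $w'$, and tends to $0$ at both ends. Pass to bending coordinates. The hypothesis is M\"obius invariant, and (\ref{frostman}) still holds for arclength with $h=1$. By lemma \ref{flat}, the arcs $\gamma^\pm=f(\Real_\pm)$ lie within angle $\pi/4$ of the positive and negative real axes. The angle tends to $0$ at $0$ and at $\infty$.

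For distinct $x,y\in\gamma^+\cup\gamma^-$ and $0<r\le\infty$ let
$$\Theta_r(x,y)=\Re\left(\frac{(x-y)^2}{|x-y|^2}\int_{-ir}^{ir}\frac{z\,dz}{(z-x)^2(z-y)^2}\right).$$
Integrating $zq(z)$ over the part of the imaginary axis with $r<|z|<R$ gives
\begin{equation}
\iint(\Theta_R-\Theta_r)\,|dx|\,|dy|=0 .
\label{cut}
\end{equation}
By residues, $\Theta_\infty=0$ if $x,y$ lie on the same arc. If $x\in\gamma^+$ and $y\in\gamma^-$, then
$$\Theta_\infty(x,y)=\Theta_\infty(y,x)=-\frac{4\pi\,\Im(\bar xy)}{|x-y|^4}\le0,$$
with equality only if $x$ and $y$ are real.

Let $\Psi_r=\Theta_r-{\bf 1}_{\{|xy|<r^2\}}\Theta_\infty$. We claim that $\iint\Psi_r\,|dx|\,|dy|\to0$ as $r\to0$ or $r\to\infty$. By scaling, this is the integral of $\Psi_1$ over pairs of points of $\gamma/r$. There
$$|\Psi_1(x,y)|\le C\int\frac{t\,dt}{(t+|x|)^2(t+|y|)^2},$$
where the integral is over $(0,1)$ if $|xy|\ge1$ and over $(1,\infty)$ otherwise. By (\ref{frostman}), the block $|x|\asymp2^i$, $|y|\asymp2^j$ has measure $O(2^{i+j})$. It therefore contributes at most $C(1+|i|+|j|)2^{-|i|-|j|}$, which is summable. So it is enough to treat one block.

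On a block $\Psi_1$ is bounded, and the part with $|x-y|<\tau$ has measure $O(\tau)$. On the rest, $x$ and $y$ approach the real axis uniformly. For real $x,y$ the integral defining $\Theta_r$ is purely imaginary, so $\Theta_1=\Theta_\infty=0$. This proves the claim.

Letting $r\to0$ and $R\to\infty$ in (\ref{cut}) now gives $\iint\Theta_\infty\,|dx|\,|dy|=0$. Hence $\gamma^+$ and $\gamma^-$ are real. \eproof

\noindent{\bf Proof of theorem \ref{critical}:}

If the theorem fails, there is an expanding sequence $X_n$ with non-fuchsian critical points $Q_n=Q(X_n,Y_n)$. By lemma \ref{converse} or \ref{wp}, $Q_n$ is bounded.

Take any limit of a subsequence. Its curve is $\gamma$, and $\mu_n$ converges to a multiple of arclength by lemma \ref{arclength}. By (\ref{frostman}) and lemma \ref{apriori}, the pairs with $|x-y|<\tau$ contribute $O(\tau^{3-2h_n})$ to $q_n(z)$ for $z\notin\gamma$. As $h_n\to1$, the equation $q_n=0$ passes to the limit. By lemma \ref{rigid}, $\gamma$ is a circle.

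So no subsequence has a bubble, and $\sup_z\|\phi_n(z)\|\to0$. For large $n$, lemma \ref{flat} then applies to every bending pair of $f_n(\Disk)$ and every $r$. In bending coordinates the imaginary axis therefore crosses $\Lambda_n$ transversely at $0$ and $\infty$, and meets it nowhere else. Thus $f_n(\Disk)$ is moderately bent. This contradicts theorem \ref{bcs}. \eproof

\begin{thebibliography}{99}
\small
\bibitem{BB07} D. Barrett and M. Bolt, Cauchy integrals and M\"obius geometry of curves, {\em Asian J. Math.} 11 (2007).
\bibitem{Bis25} C. Bishop, Weil-Petersson curves, $\beta$-numbers, and minimal surfaces, {\em Ann. of Math.} 202 (2025).
\bibitem{Bla20} S. Blatt, The gradient flow of the M\"obius energy: $\varepsilon$-regularity and consequences, {\em Anal. PDE} 13 (2020).
\bibitem{Bow79} R. Bowen, Hausdorff dimension of quasi-circles, {\em Publ. Math. IHES} 50 (1979).
\bibitem{Bri10} M. Bridgeman, Hausdorff dimension and the Weil-Petersson extension to quasifuchsian space, {\em Geom. Topol.} 14 (2010).
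\bibitem{BBVW25} M. Bridgeman, K. Bromberg, F. Vargas Pallete and Y. Wang, Universal Liouville action as a renormalized volume and its gradient flow, {\em Duke Math. J.} 174 (2025).
\bibitem{BCS26} M. Bridgeman, R. Canary and A. Sambarino, Bending, entropy and proper affine actions of surface groups, arXiv:2602.20146.
\bibitem{BT08} M. Bridgeman and E. Taylor, An extension of the Weil-Petersson metric to quasi-Fuchsian space, {\em Math. Ann.} 341 (2008).
\bibitem{BS94} P. Buser and P. Sarnak, On the period matrix of a Riemann surface of large genus, {\em Invent. Math.} 117 (1994).
\bibitem{Cui00} G. Cui, Integrably asymptotic affine homeomorphisms of the circle and Teichm\"uller spaces, {\em Sci. China Ser. A} 43 (2000).
\bibitem{DSV26} S. Douba, A. Sambarino and F. Vargas Pallete, On local minimality of Hausdorff dimension for round limit sets, arXiv:2610.20358.
\bibitem{EKMR14} O. El-Fallah, K. Kellay, J. Mashreghi and T. Ransford, {\em A Primer on the Dirichlet Space}, Cambridge Univ. Press, 2014.
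\bibitem{FHW94} M. Freedman, Z.-X. He and Z. Wang, M\"obius energy of knots and unknots, {\em Ann. of Math.} 139 (1994).
\bibitem{Gar75} F. Gardiner, Schiffer's interior variation and quasiconformal mapping, {\em Duke Math. J.} 42 (1975).
\bibitem{GO79} F. Gehring and B. Osgood, Uniform domains and the quasi-hyperbolic metric, {\em J. Analyse Math.} 36 (1979).
\bibitem{Ivr15} O. Ivrii, Quasicircles of dimension $1+k^2$ do not exist, arXiv:1511.07240.
\bibitem{McM08} C. McMullen, Thermodynamics, dimension and the Weil-Petersson metric, {\em Invent. Math.} 173 (2008).
\bibitem{Nay97} S. Nayatani, Patterson-Sullivan measure and conformally flat metrics, {\em Math. Z.} 225 (1997).
\bibitem{OH91} J. O'Hara, Energy of a knot, {\em Topology} 30 (1991).
\bibitem{RS91} S. Richter and C. Sundberg, A formula for the local Dirichlet integral, {\em Michigan Math. J.} 38 (1991).
\bibitem{SX91} P. Sarnak and X. Xue, Bounds for multiplicities of automorphic representations, {\em Duke Math. J.} 64 (1991).
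\bibitem{Sul79} D. Sullivan, The density at infinity of a discrete group of hyperbolic motions, {\em Publ. Math. IHES} 50 (1979).
\bibitem{TT06} L. Takhtajan and L.-P. Teo, Weil-Petersson metric on the universal Teichm\"uller space, {\em Mem. Amer. Math. Soc.} 183 (2006).
\bibitem{Teo09} L.-P. Teo, The Weil-Petersson geometry of the moduli space of Riemann surfaces, {\em Proc. Amer. Math. Soc.} 137 (2009).
\bibitem{Yue91} C. Yue, Integral formulas for the Laplacian along the unstable foliation and applications to rigidity problems for manifolds of negative curvature, {\em Ergodic Theory Dynam. Systems} 11 (1991).
\end{thebibliography}

\end{document}
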